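\documentclass[10pt]{amsart}
\usepackage[a4paper, total={6in, 8in}]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{lemA}{Lemma A}
\newtheorem*{lemB}{Lemma B}
\newtheorem*{lemC}{Lemma C}
\newtheorem*{lemD}{Lemma D}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{coro}[lemm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lemm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{Wandering intervals for unimodal maps with negative Schwarzian derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $C^\infty$ unimodal map with negative Schwarzian derivative can have a wandering interval, and we find a sharp threshold for the asymmetry at the turning point that this requires.
\end{abstract}

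\maketitle

\section{Introduction}

The kneading sequence of a unimodal map does not see the intervals on which every iterate is monotone. Such an interval is either attracted to periodic orbits or wanders. To pass from a combinatorial classification of maps to a topological one, it is therefore necessary to know when wandering intervals occur.

Denjoy \cite{De} excluded them for $C^2$ circle diffeomorphisms. Guckenheimer \cite{Gu} excluded them for unimodal maps with negative Schwarzian derivative and a non-degenerate critical point. Later work replaced the assumption on the Schwarzian derivative by smoothness and allowed several critical points, provided that these are non-flat: see Yoccoz \cite{Yo}, de Melo and van Strien \cite{MS89}, Lyubich \cite{Ly}, Blokh and Lyubich \cite{BL}, Martens, de Melo and van Strien \cite{MMS}, and van Strien and Vargas \cite{SV}. Smoothness alone is not enough. Hall \cite{Ha}, Sharkovskii and Ivanov \cite{SI} and de Melo \cite{Me} constructed $C^\infty$ examples with flat critical points, with no control on the sign of the Schwarzian derivative.

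The proofs for interval maps use that the map is nearly symmetric about each turning point, and de Faria and van Strien \cite{FS} point out that it is unclear how far this symmetry is needed. For unimodal maps that follow a different power law on each side of the turning point, Kozlovski and van Strien \cite{KS} excluded wandering intervals in a period doubling case, and Olivares-Vinales and Shen \cite{OS} then excluded them for all combinatorics. This suggests that Guckenheimer's theorem might hold with no assumption at the turning point at all. To our knowledge that question has remained open. We show that the answer is negative, even for $C^\infty$ maps.

We call a continuous map $f\colon[-1,1]\to[-1,1]$ \emph{S-unimodal} if
\begin{itemize}
\item $f(-1)=f(1)=-1$, and $f$ is $C^3$ on $[-1,1]\setminus\{0\}$;
\item $Df>0$ on $[-1,0)$ and $Df<0$ on $(0,1]$;
\item $Sf=D^3f/Df-\frac32(D^2f/Df)^2\le0$ on $[-1,1]\setminus\{0\}$.
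\end{itemize}
A non-degenerate interval is \emph{wandering} if its iterates are pairwise disjoint and none of its points is asymptotic to a periodic orbit.

Let $\tau$ be the involution that exchanges the two sides of $0$ and satisfies $f\circ\tau=f$. Put
\[
q(x)=f(0)-f(x),\qquad \ell(x)=\frac{x\,Dq(x)}{q(x)}\quad(x\ne0).
\]
We call $\ell(x)$ the \emph{local order} at $x$. It is constant on a side where $q$ is a power of $|x|$. Differentiating $q\circ\tau=q$ gives
\begin{equation}\label{eq:tau}
\frac{d\log|\tau(x)|}{d\log|x|}=\frac{\ell(x)}{\ell(\tau(x))}.
\end{equation}
For $m>1$ and $\kappa\ge1$, let $\cS(m,\kappa)$ be the class of S-unimodal maps such that
\[
\ell(x)\ge m\quad\text{and}\quad \ell(x)\le\kappa\,\ell(\tau(x))\qquad\text{for all $x\neq0$ close to $0$.}
\]
Thus $\kappa$ bounds the asymmetry. Flat turning points are allowed.

\begin{mainthm}
Let $m>1$ and $\kappa\ge1$.
\begin{enumerate}
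\item If $\kappa\le m$, then no map in $\cS(m,\kappa)$ has a wandering interval.
\item If $\kappa>m$, then $\cS(m,\kappa)$ contains a $C^\infty$ map that has a wandering interval and satisfies $Sf<0$ on $[-1,1]\setminus\{0\}$. For each finite $r$, it also contains a $C^r$ map with these two properties whose local order is bounded.
\end{enumerate}
\end{mainthm}

The maps in (2) are not topologically conjugate to any quadratic map. The last sentence shows that flatness is not the cause of this.

Part (1) is a special case of the following criterion.

\begin{theo}\label{th:crit}
Let $f$ be S-unimodal. Suppose that there are constants $C>1$ and $m_0>1$ such that the following hold near $0$.
\begin{enumerate}
\item[(H1)] For $x>0$, the ratio $\ell(x)/\ell(\tau(x))$ is within a factor $C$ of a positive monotone function.
\item[(H2)] For each $x$ with $|\tau(x)|<|x|/C$ there is $m=m(x)\ge m_0$ such that
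\[
|x|^m\le C|\tau(x)|\qquad\text{and}\qquad q(tx)\le Ct^mq(x)\quad\text{for all }0<t<1.
\]
\end{enumerate}
Then $f$ has no wandering interval.
\end{theo}

This criterion applies to turning points that are both flat and asymmetric. It assumes $Sf\le0$, so it does not contain the $C^2$ theorem of \cite{OS}.

\begin{coro}\label{co:flat}
Let $f$ be S-unimodal. Suppose that on each side of $0$ the germ of $q$ is a constant multiple of $|x|^a$ with $a\ge1$, or of $\exp(-|x|^{-a})$ with $a>0$, the two sides being chosen independently. Then $f$ has no wandering interval.
\end{coro}

The classical symmetry hypothesis is that $\tau$ is Lipschitz. It turns out to be optimal in the H\"older scale.

\begin{coro}\label{co:holder}
An S-unimodal map for which $\tau$ is Lipschitz has no wandering interval. For every $\gamma<1$ there is a $C^\infty$ S-unimodal map with a wandering interval for which $\tau$ is $\gamma$-H\"older.
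\end{coro}

The idea behind both parts of the Main Theorem comes from \cite{OS}. There the closest returns of a wandering interval to the turning point are shown to lie on one side, and two rates are compared. The logarithmic length of these returns must grow quickly, while their logarithmic distance to the turning point cannot. We prove the underlying inequality without assuming a power law. The two rates are then $m$ and $\kappa$, which gives (1). For (2) we read the same inequality as a recipe. We lower the local order to $m$ on a sparse sequence of intervals, and choose the critical value so that each of them is mapped into the next. To prescribe derivatives along the critical orbit we let it wait near a repelling fixed point, a standard device (compare \cite{HK}).

\section{Proof of the Main Theorem}

We reduce the results to Lemmas A--D, which are proved in Section~\ref{s:lemmas}. Positive constants $c$ and $C$ may change from line to line but never depend on $k$. We write $a\asymp b$ if $ca\le b\le Ca$.

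A \emph{homterval} is a non-degenerate compact interval on which every iterate of $f$ is injective. A homterval is wandering as soon as one of its points is not asymptotic to a periodic orbit (Lemma~\ref{le:hom}).

\subsection{Maps without wandering intervals}\label{ss:no}

Suppose that an S-unimodal map $f$ has a wandering interval. At most one of its iterates contains $0$, so $f$ has a wandering homterval. Enlarge it to a maximal homterval $Q$, which is again wandering. If an iterate of $Q$ contains $0$, replace $Q$ by the maximal homterval containing the next iterate. The new interval contains $f(0)$ and is wandering, so none of its iterates contains $0$. Thus we may assume that
\[
Q\text{ is a maximal homterval, $Q$ is wandering, and }0\notin Q_n:=f^n(Q)\text{ for all }n\ge0.
\]
The intervals $Q_n$ accumulate at $0$. Otherwise we could modify $f$ near $0$, without changing the orbit of $Q$, into a $C^3$ unimodal map with a non-degenerate critical point. Such a map has no wandering interval \cite{MMS}.

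The intervals $q(Q_n)=f(0)-Q_{n+1}$ are pairwise disjoint subsets of $(0,\infty)$, and they accumulate at $0$.

\begin{defi}
The \emph{closest return times} are defined by $s(0)=0$ and by letting $s(k+1)$ be the first $n>s(k)$ such that $q(Q_n)$ lies to the left of $q(Q_{s(k)})$.
\end{defi}

Write
\[
q(Q_{s(k)})=[b_k,a_k],\qquad \eta_k=b_k/a_k,\qquad B_k=\{x:q(x)<a_k\}.
\]
Let $u_k,v_k$ be the endpoints of $Q_{s(k)}$, with $|u_k|<|v_k|$. The interval $B_k$ has endpoints $v_k$ and $\tau(v_k)$, and it contains $Q_{s(k+1)}$. Let $w_k$ be the endpoint of $B_k$ that lies on the same side of $0$ as $Q_{s(k+1)}$.

The first lemma corresponds to Lemmas B and C of \cite{OS}. It makes no assumption at the turning point.

\begin{lemA}
There is a constant $C$ such that, whenever $\eta_k\le1/8$ and $|v_{k+1}|\le|w_k|/2$,
\[
|\tau(w_k)|+|u_{k+1}|\le C\eta_k|v_{k+1}|.
\]
\end{lemA}

\begin{lemB}
If \textup{(H1)} holds, then $\eta_k\to0$, and $|v_{k+1}|\le|w_k|/2$ for all large $k$.
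\end{lemB}

\begin{proof}[Proof of Theorem~\ref{th:crit}]
Suppose that $f$ has a wandering interval. By Lemmas A and B, for large $k$,
\[
|\tau(v_{k+1})|<|\tau(w_k)|<|v_{k+1}|<|w_k|.
\]
So, for large $k$, both $v_k$ and $w_k$ are the endpoint of $B_k$ farther from $0$. Hence $w_k=v_k$. By Lemma A, $|\tau(v_k)|/|v_k|\to0$, so (H2) applies at $v_k$. Put
\[
m_k=m(v_k),\qquad X_k=\log\frac1{|v_k|},\qquad L_k=\log\frac{v_k}{u_k},\qquad E_k=\log\frac1{\eta_k}.
\]
Lemma A and (H2) give a constant $C$ such that, for large $k$,
\begin{equation}\label{eq:rates}
E_k\ge m_kL_k-C,\qquad L_{k+1}\ge E_k-C,\qquad X_{k+1}\le m_kX_k-E_k+C.
\end{equation}
Since $E_k\to\infty$ and $m_k\ge m_0>1$, the first two inequalities show that $E_k$ grows at least exponentially.

Let $\rho_k=X_k/L_k>0$. The first inequality gives $m_kX_k\le(E_k+C)\rho_k$. The other two then give
\[
\rho_{k+1}\le\frac{E_k+C}{E_k-C}\,\rho_k-1 .
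\]
Fix a large $k_0$ and put $\Pi_k=\prod_{j=k_0}^{k-1}(E_j+C)/(E_j-C)$. This sequence is bounded, and
\[
\rho_{k+1}/\Pi_{k+1}\le\rho_k/\Pi_k-1/\Pi_{k+1}.
\]
Hence $\rho_k$ is eventually negative, a contradiction.
\end{proof}

\begin{proof}[Proof of part (1) of the Main Theorem]
Let $f\in\cS(m,\kappa)$ with $\kappa\le m$. Near $0$ the ratio $\ell(x)/\ell(\tau(x))$ lies in $[1/\kappa,\kappa]$, so (H1) holds. Integrating \eqref{eq:tau} gives $|\tau(x)|\ge c|x|^\kappa\ge c|x|^m$. Integrating $\ell\ge m$ gives $q(tx)\le t^mq(x)$. So (H2) holds with $m(x)=m$.
\end{proof}

\subsection{A map with a wandering interval}\label{ss:yes}

Let $1<m<\kappa$, and fix $\mu$ and $\theta$ with
\[
m<\mu<\theta<\kappa .
\]
Fix $N\ge\kappa\max(m,2)$ so large that
\begin{equation}\label{eq:N}
1-\frac\theta N>\max\Big(\frac1\theta,\frac\theta\kappa\Big),\qquad 1+\frac{2\kappa}N<m,\qquad(\theta-1)(N-\theta)>2\kappa .
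\end{equation}
Let $\phi(X)=N+\delta\log X$. We take $\delta=1$ for the $C^\infty$ example, and $\delta=0$ for the example with bounded local order.

Fix a $C^\infty$ function $\beta\colon\R\to[0,1]$ that vanishes on $[-1,1]$ and equals $1$ outside $(-2,2)$. For a large constant $X_*$, put
\[
\omega(X)=\beta(X/X_*),\qquad \zeta(X)=\prod_{k\ge1}\beta\Big(\frac{X-\theta^k}{\mu^k}\Big).
\]
For large $X$, at most one factor in the product differs from $1$. Define $\ell_\pm$ on $[0,\infty)$ by
\begin{align*}
\log\ell_+&=(1-\omega)\log2+\omega\big((1-\zeta)\log m+\zeta\log\phi\big),\\
\log\ell_-&=\log\ell_+-\omega\zeta\log\kappa ,
\end{align*}
and put
\[
P(X)=\int_0^X\ell_+,\qquad \Theta(X)=\int_0^X\frac{\ell_+}{\ell_-}.
\]
Define $q$ on $[-1,1]$ by $q(0)=0$ and
\begin{equation}\label{eq:q}
q\big(e^{-X}\big)=q\big(-e^{-\Theta(X)}\big)=2e^{-P(X)}\qquad(X\ge0).
\end{equation}
The local orders of $q$ at these two points are $\ell_+(X)$ and $\ell_-(X)$. We have $q(x)=2x^2$ for $|x|\ge e^{-X_*}$. For large $k$ the local order equals $m$ on
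\[
Z_k=\big[\exp(-\theta^k-\mu^k),\ \exp(-\theta^k+\mu^k)\big].
\]
Let $\chi\colon\R\to[0,1]$ be $C^\infty$, supported in $[-\frac1{10},\frac1{10}]$ and equal to $1$ on $[-\frac1{20},\frac1{20}]$. Consider the family
\[
f_t=1-q-t\chi .
\]
On $[-\frac1{20},\frac1{20}]$ we have $f_t(0)-f_t=q$, in agreement with our earlier notation.

\begin{lemC}
If $X_*$ is large, then for all small $t\ge0$ the map $f_t$ belongs to $\cS(m,\kappa)$, and $Sf_t<0$ on $[-1,1]\setminus\{0\}$. If $\delta=1$, then $f_t$ is $C^\infty$. If $\delta=0$, then $f_t$ is $C^r$ for every integer $r<N/\kappa$, and its local order is bounded. In both cases,
\begin{equation}\label{eq:asym}
P(X)\sim X\phi(X)\quad\text{and}\quad\Theta(X)\sim\kappa X\qquad\text{as }X\to\infty.
\end{equation}
\end{lemC}

\begin{defi}
Let $V=(-\frac78,\frac78)$. A \emph{return branch} of $f_t$, of \emph{time} $p$, is an increasing diffeomorphism $H$ from $V$ onto an interval such that
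\[
f_t^{p-1}\big(f_t(0)-H(z)\big)=z\qquad\text{for all }z\in V .
\]
\end{defi}

Thus $f_t^p=H^{-1}\circ q$ at every point near $0$ where the right hand side is defined. Up to an affine map, $H$ is an inverse branch of $f_t^{p-1}$, so $SH\ge0$. By the Koebe principle \eqref{eq:koebe},
\begin{equation}\label{eq:H}
DH(z)\asymp DH(0)\qquad\text{for }|z|\le\tfrac34,
\end{equation}
with absolute constants. Put
\[
\sigma_k=P(\theta^{k-1})-\theta^k .
\]

\begin{lemD}
There are arbitrarily small $t>0$ such that, for every large $k$, the map $f_t$ has a return branch $H_k$ with the following properties:
\begin{enumerate}
\item $|\log DH_k(0)+\sigma_k|\le m^k$;
\item $H_k(-x_k)=0$ for some $x_k$ with $0<x_k\le\exp(-\theta^k-\mu^k)$.
\end{enumerate}
\end{lemD}

\begin{proof}[Proof of part (2) of the Main Theorem]
Let $f=f_t$ be given by Lemma D, and let $p_k$ be the time of $H_k$. By Lemma C, it only remains to find a wandering interval.

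Let $z_\pm=\exp(-\theta^k\pm\mu^k)$ be the endpoints of $Z_k$. By \eqref{eq:H} and Lemma D,
\[
H_k(z_\pm)\asymp DH_k(0)\,(z_\pm+x_k)\asymp DH_k(0)\,z_\pm ,
\]
and therefore
\[
\log H_k(z_\pm)=-P(\theta^{k-1})\pm\mu^k+O(m^k).
\]
Since the local order equals $m$ on $Z_{k-1}$,
\[
|\log q(x)+P(\theta^{k-1})|\le m\mu^{k-1}+\log2\qquad\text{for }x\in Z_{k-1}.
\]
Now $\mu^k-m\mu^{k-1}=(\mu-m)\mu^{k-1}$ is much larger than $m^k$. So there is $k_1$ such that $q(Z_{k-1})\subset H_k(Z_k)$ for all $k>k_1$. This means that
\[
f^{p_k}\text{ maps }Z_{k-1}\text{ injectively into }Z_k\qquad(k>k_1).
\]
Hence $Z_{k_1}$ is a homterval, and the orbit of each of its points accumulates at $0$. The point $0$ is not periodic, because $f^{p_k}(0)=-x_k$ is non-zero and tends to $0$. So no point of $Z_{k_1}$ is asymptotic to a periodic orbit, and $Z_{k_1}$ is wandering by Lemma~\ref{le:hom}.
\end{proof}

\subsection{Proof of the corollaries}

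\begin{proof}[Proof of Corollary~\ref{co:flat}]
On each side, $\ell$ is either constant or comparable to $\log(1/q)$. This gives (H1).

Since $q$ is Lipschitz, $|\tau(x)|\ge c\,q(\tau(x))=c\,q(x)$. On a side where $q$ is linear, (H2) is therefore vacuous once $C$ is large. On a side where $q$ is a multiple of $|x|^a$ with $a>1$, it holds with $m(x)=a$. On a flat side, take $m(x)=\ell(x)=a|x|^{-a}$. Then $|x|^{m(x)}\le Cq(x)$. Also $q(tx)\le t^{m(x)}q(x)$, because $\ell$ increases towards $0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:holder}]
A Lipschitz involution is bi-Lipschitz. In that case (H1) follows from \eqref{eq:tau}, and (H2) is vacuous.

For the second statement, choose $1<m<\kappa$ with $1/\kappa>\gamma$, and take the $C^\infty$ map of the Main Theorem. By \eqref{eq:tau}, $|\tau(x)|\le C|x|^{1/\kappa}$ and $|D\tau(x)|\le C|\tau(x)/x|\le C|x|^{1/\kappa-1}$. So $\tau$ is H\"older with exponent $1/\kappa$.
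\end{proof}

\section{Proof of Lemmas}\label{s:lemmas}

\subsection{Cross-ratios, the Koebe principle and homtervals}

If $J\subset T$ are intervals and $T\setminus J$ has two components $T'$ and $T''$, put
\[
D(T,J)=\frac{|T|\,|J|}{|T'|\,|T''|}.
\]
Let $h$ be a diffeomorphism between bounded intervals, defined on $T=(a,b)$, with $Sh\ge0$. Every inverse branch of an iterate of an S-unimodal map is of this kind. The function $|Dh|^{-1/2}$ is concave, and this has two standard consequences \cite[Chapter IV]{MS93}. The first is
\begin{equation}\label{eq:cr}
D(h(T),h(J))\le D(T,J).
\end{equation}
The second is the Koebe principle, in the form
\begin{equation}\label{eq:koebe}
(z-a)^2|Dh(z)|\text{ is non-decreasing,}\qquad (b-z)^2|Dh(z)|\text{ is non-increasing.}
\end{equation}

The next lemma replaces the power law at the turning point.

\begin{lemm}\label{le:convex}
Let $f$ be S-unimodal. There is $C$ such that, whenever $x$ lies strictly between $0$ and $y$,
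\[
|Dq(x)|\le C|Dq(y)|,\qquad |Dq(x)|\le\frac{Cq(y)}{|y-x|},\qquad q(x)\le C\,\frac xy\,q(y).
\]
\end{lemm}

\begin{proof}
We treat the right side. The function $g=|Dq|^{-1/2}$ is convex and positive on $(0,1]$, so it has a limit in $[0,\infty]$ at $0$. If the limit were $0$, then $g(x)\le xg(1)$, and $Dq$ would not be integrable. So $g$ is bounded away from zero, and convexity gives
\[
g(y)\le\max(g(x),g(1))\le Cg(x).
\]
This is the first inequality. The other two follow from it by integration.
\end{proof}

The following fact is classical; compare \cite[Chapter II]{MS93}.

\begin{lemm}\label{le:hom}
Let $J$ be a homterval of an S-unimodal map $f$. If some point of $J$ is not asymptotic to a periodic orbit, then $J$ is wandering.
\end{lemm}

\begin{proof}
Suppose that $f^i(J)$ meets $f^{i+p}(J)$ for some $p\ge1$. Put $J_n=f^{i+np}(J)$ and $K=\bigcup_{n\ge0}J_n$. Then $K$ is an interval and $f^p(K)\subset K$.

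We may assume that $0$ is not interior to any $f^j(K)$. Indeed, if it is, then two consecutive intervals $f^j(J_n)$ and $f^j(J_{n+1})$ lie on opposite sides of $0$ and meet at $0$. Their images then have a common interior point. After increasing $i$, consecutive intervals $J_n$ therefore have common interior points. Every interior point of $f^j(K)$ is now interior to an iterate of $J$, so it is not $0$.

Thus $f^p$ maps $K$ monotonically into itself, and every point of $J$ is asymptotic to a periodic orbit, contrary to the hypothesis. So the iterates of $J$ are pairwise disjoint. Their lengths tend to zero, so no point of $J$ is asymptotic to a periodic orbit.
\end{proof}

\subsection{Proof of Lemma A}

In this subsection and the next we use the notation of \S\ref{ss:no}. Let $T_k$ be the open interval with endpoints $0$ and $w_k$. We begin with two classical pull-back statements, which are also used in \cite{OS}.

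\begin{lemm}\label{le:pull}
For every $k$ the following hold.
\begin{enumerate}
\item $f^{s(k+1)-s(k)-1}$ maps a neighborhood of $Q_{s(k)+1}$ diffeomorphically onto $B_k$.
\item $f^{s(k+1)}$ maps a neighborhood of $Q$ diffeomorphically onto $T_k$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $W$ be $B_k$ or $T_k$. For $j\le s(k+1)$, let $W_j$ be the component of $f^{-(s(k+1)-j)}(W)$ that contains $Q_j$. It does not contain $\pm1$. If $j<s(k+1)$ and $0\notin W_j$, then $f$ maps $W_j$ diffeomorphically onto $W_{j+1}$. If $j<s(k+1)$ and $0\in W_j$, then $W_j$ is invariant under $\tau$. In that case $W_j\supset\overline{B_k}$, because $\max_{Q_j}q\ge a_k$.

(1) Let $W=B_k$, and suppose that $0\in W_j$ with $s(k)<j<s(k+1)$. Then $W_j\supset Q_{s(k)}$, so $Q_n\subset B_k$ for $n=s(k)+s(k+1)-j$. Since $s(k)<n<s(k+1)$, this contradicts the definition of $s(k+1)$.

(2) Let $W=T_k$, and suppose that $0\in W_j$ for some $j<s(k+1)$. Take $j$ maximal. Then $W_j\supset T_k$, and $f^{s(k+1)-j}$ maps $T_k$ monotonically into itself. This is impossible, since $T_k$ contains the wandering interval $Q_{s(k+1)}$.
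\end{proof}

\begin{proof}[Proof of Lemma A]
The two sides play the same role, so assume that $w_k>0$. Write
\[
B_k=(-w',w),\qquad J=Q_{s(k+1)}=[u,v],\qquad \eta=\eta_k,\qquad p=s(k+1)-s(k).
\]
We must show that $w'+u\le C\eta v$.

By Lemma~\ref{le:pull}(1), there is a diffeomorphism $h$ defined on $B_k$ such that $Sh\ge0$,
\[
f^{p-1}\big(f(0)-h(z)\big)=z,\qquad h(J)=[b_k,a_k].
\]
By Lemma~\ref{le:pull}(2), the interval $f(0)-h(T_k)$ does not contain $f(0)$. So $h>0$ on $T_k=(0,w)$. If $h$ has a zero in $B_k$, call it $-x$; then $x\ge0$. If it has none, put $x=w'$.

In either case $h>0$ on $(-x,w)$, so one component of $h((-x,w))\setminus h(J)$ has length at most $b_k$. By \eqref{eq:cr},
\[
\frac1{2\eta}\le\frac{a_k-b_k}{b_k}\le D((-x,w),J)\le\frac{2(w+x)v}{(x+u)w}.
\]
Since $v\le w/2$, this gives $x+u\le4\eta v+2\eta x$. Hence
\begin{equation}\label{eq:xu}
x+u\le8\eta v .
\end{equation}
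As in \cite{OS}, there are two cases.

\medskip\noindent\textbf{Case 1.} $h$ has no zero. Then $x=w'$, and \eqref{eq:xu} is the required bound.

\medskip\noindent\textbf{Case 2.} $h(-x)=0$. Then $h$ is increasing and $h(v)=a_k$. The map $G=f^p=h^{-1}\circ q$ sends $B_k$ into $[-x,v)\subset B_k$. It decreases to the left of $0$ and increases to the right, and $G(0)=-x$.

By \eqref{eq:xu}, $x\le v$. So \eqref{eq:koebe} gives $Dh(z')\le16\,Dh(z)$ for $-x\le z\le z'\le v$. Integrating over $z'\in[z,v]$, we get $a_k-h(z)\le32v\,Dh(z)$. Therefore
\begin{equation}\label{eq:DG}
|DG(y)|\le64\,\frac v{a_k}\,|Dq(y)|\qquad\text{whenever }y\ne0\text{ and }q(y)\le a_k/2 .
\end{equation}

Suppose that $w'\ge K\eta v$, where $K$ is a large constant. Then $x\le8w'/K$. On $[-x,0)$, Lemma~\ref{le:convex} gives $q\le a_k/2$ and $|Dq|\le Ca_k/w'$. By \eqref{eq:DG},
\[
|DG|\le Cv/w'\quad\text{on }[-x,0),\qquad\text{and so}\qquad G(-x)\le Cv/K\le v/2 .
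\]
On $(0,v/2]$ we have $q\le q(v)<\eta a_k$, and $|Dq|\le C\eta a_k/v$ by Lemma~\ref{le:convex}. So $|DG|\le C\eta$ there. Consequently, if $K$ is large enough,
\begin{equation}\label{eq:DG2}
|DG^2(y)|\le C\eta v/w'\le C/K<1\qquad\text{for all }y\in[-x,0)\text{ with }G(y)>0 .
\end{equation}

We claim that every $G$-orbit in $B_k$ is asymptotic to a periodic orbit. This is clear for an orbit that eventually stays in one closed side of $0$, because $G$ is monotone there. Any other orbit contains a point $y\in[-x,0)$ with $G(y)>0$. In that case there is $z\in(0,x)$ with $G(-z)=0$, and $y\in[-x,-z]$. The map $G^2$ is monotone on $[-x,-z]$, and it sends $-z$ to $-x$, the minimum of $G$. By \eqref{eq:DG2}, it maps $[-x,-z]$ into itself. This proves the claim.

The claim contradicts the fact that $J\subset B_k$ is wandering. So $w'<K\eta v$, and together with \eqref{eq:xu} this proves the lemma.
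\end{proof}

\subsection{Proof of Lemma B}

\begin{proof}[Proof of Lemma B]
Let $J_k^+$ and $J_k^-$ be the components of $q^{-1}([b_k,a_k])$ to the right and to the left of $0$. Put $L_k^\pm=\int_{J_k^\pm}dx/|x|$. Let $\epsilon=\epsilon(k)\in\{+,-\}$ be the side of $Q_{s(k+1)}$. Then
\begin{equation}\label{eq:space}
|v_{k+1}|\le e^{-L_k^\epsilon}|w_k| .
\end{equation}

Since $Q$ is a maximal homterval, the neighborhoods in Lemma~\ref{le:pull}(2) shrink to $Q$. By \eqref{eq:cr}, $D_k:=D(T_k,Q_{s(k+1)})\to\infty$. By \eqref{eq:space},
\[
D_k=\frac{w_k\,(v_{k+1}-u_{k+1})}{u_{k+1}\,(w_k-v_{k+1})}\le\frac{e^{L_{k+1}^\epsilon}-1}{1-e^{-L_k^\epsilon}} .
\]
Using $1-e^{-L}\ge\frac12\min(1,L)$ and the concavity of the logarithm, we obtain
\begin{equation}\label{eq:grow}
L_{k+1}^\epsilon\ge K_k\min(1,L_k^\epsilon),\qquad K_k:=\log(1+D_k/2)\to\infty .
\end{equation}
Note that a positive sequence satisfying such an inequality for all large $k$ tends to infinity.

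For $x>0$, put $r(x)=\ell(x)/\ell(\tau(x))$. By (H1), after exchanging the roles of the two sides if necessary, we may assume that $r(x')\ge c\,r(x)$ for all small $0<x'\le x$. Let $r_k$ be the value of $r$ at the left endpoint of $J_k^+$. By \eqref{eq:tau}, $L_k^-=\int_{J_k^+}r\,dx/x$. So, for large $k$,
\[
r_k\ge c,\qquad L_k^-\le Cr_kL_k^+,\qquad L_{k+1}^-\ge c\,r_kL_{k+1}^+ .
\]
If $\epsilon(k)=+$, these inequalities and \eqref{eq:grow} give
\[
L_{k+1}^-\ge cK_k\min(1,L_k^-).
\]
If $\epsilon(k)=-$, this follows from \eqref{eq:grow} directly. Hence $L_k^-\to\infty$. By Lemma~\ref{le:convex}, $\eta_k\le Ce^{-L_k^-}\to0$.

By \eqref{eq:space}, it remains to show that $L_k^+\to\infty$. This is clear if $r$ is bounded near $0$. Otherwise $r(x)\to\infty$ as $x\to0$, so $|\tau(x)|<x$ for small $x>0$, by \eqref{eq:tau}. If $k$ is large and $\epsilon(k)=-$, then Lemma A applies by \eqref{eq:space}. It gives $\tau(w_k)<|w_k|$, which is impossible. So $\epsilon(k)=+$ for all large $k$, and \eqref{eq:grow} gives $L_k^+\to\infty$.
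\end{proof}

\subsection{Proof of Lemma C}

From here on we use the notation of \S\ref{ss:yes}.

\begin{proof}[Proof of Lemma C]
By construction,
\[
\min(m,2)\le\ell_-\le\ell_+\le\kappa\ell_-
\]
everywhere, and $m\le\ell_\pm\le\phi$ for $X\ge2X_*$. For $X\ge2X_*$ outside the intervals $|X-\theta^k|<2\mu^k$, we have $\ell_+=\phi$ and $\ell_-=\phi/\kappa$. The union of these intervals has density zero, since $\mu<\theta$. This gives \eqref{eq:asym}.

Near $X=\theta^k$, each derivative of $\zeta$ is $O(\mu^{-k})$, while $\log\phi=O(\log k)$. Each derivative of $\omega$ is $O(1/X_*)$ and is supported where $\log\phi=O(\log\log X_*)$. So each derivative of positive order of $\log\ell_\pm$ is bounded, and the bound tends to zero as $X_*\to\infty$.

Let a dot denote differentiation with respect to $\log|x|$. It equals $-d/dX$ on the right side and $-(\ell_-/\ell_+)\,d/dX$ on the left side. So the same bounds hold for the dotted derivatives of $\lambda=\log\ell$, where $\ell$ is the local order of $q$. The chain rule for the Schwarzian derivative gives
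\[
x^2Sq(x)=\ddot\lambda-\tfrac12\dot\lambda^2-\tfrac12(\ell^2-1).
\]
Since $\ell\ge\min(m,2)>1$, this is negative when $X_*$ is large. We also require $e^{-X_*}<\frac1{20}$.

Where $\chi$ is locally constant, $Df_t=-Dq$ and $Sf_t=Sq$. On the compact set $\frac1{20}\le|x|\le\frac1{10}$, the map $f_t$ is $C^3$ close to $1-2x^2$ for small $t$. So $f_t$ is S-unimodal and $Sf_t<0$ away from $0$. By \eqref{eq:q} and the bounds on $\ell_\pm$, it belongs to $\cS(m,\kappa)$. Its local order is bounded if $\delta=0$.

Finally, $x^nD^nq/q$ is a polynomial of degree at most $n$ in $\ell$ and its dotted derivatives, each of which is $O(\phi)$. Since $\Theta(X)\ge X$, at both points in \eqref{eq:q} we have, for large $X$,
\[
|D^nq|\le C_n\,\phi(X)^n\exp\big(-P(X)+n\Theta(X)\big).
\]
By \eqref{eq:asym}, this tends to zero for every $n$ if $\delta=1$, and for $n<N/\kappa$ if $\delta=0$. The smoothness statements follow.
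\end{proof}

\subsection{Proof of Lemma D}

Let $R_\pm(z)=\pm\sqrt{(1-z)/2}$ be the inverse branches of $1-2x^2$. In the coordinate $z=\cos\vartheta$, they are the maps $\vartheta\mapsto(\pi\mp\vartheta)/2$. From this one checks the following.
\begin{itemize}
\item For $n\ge1$, the intervals $R_+^n(V)$, $R_-^n(V)$ and $R_+R_-^n(V)$ avoid $[-\frac1{10},\frac1{10}]$. So $R_+^n$ and $R_+R_-^n$ are inverse branches of iterates of $f_t$ on $V$, for every small $t$.
\item For $n\ge3$, we have $R_+^n(V)\subset[\frac14,\frac34]$ and $|DR_+^n(0)|\asymp2^{-n}$.
\item The map $g_n=1-R_+R_-^n$ is increasing on $V$, with $g_n\asymp4^{-n}$ and $Dg_n(0)\asymp4^{-n}$.
\end{itemize}

For a return branch $H$, put $\sigma(H)=-\log DH(0)$. A \emph{$k$-window} is a compact interval $\Omega$ of parameters, together with a return branch $H^t$ of $f_t$ for each $t\in\Omega$, such that $H^t(z)$ is continuous in $(t,z)$ and
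\begin{enumerate}
\item[(W1)] $|\sigma(H^t)-\sigma_k|\le m^k$ for all $t\in\Omega$;
\item[(W2)] $H^t$ has a zero $-x(t)\in[-\frac12,0]$ for all $t\in\Omega$, and $x(t)$ takes the values $0$ and $\frac12$ at the endpoints of $\Omega$.
\end{enumerate}

\begin{lemm}\label{le:window}
If $k$ is large, every $k$-window $\Omega$ contains a $(k+1)$-window $\widetilde\Omega$ such that
\[
0<x(t)\le\exp(-\theta^k-\mu^k)\qquad\text{for all }t\in\widetilde\Omega ,
\]
where $x(t)$ refers to the $k$-window.
\end{lemm}

\begin{proof}
Let $Y$ be the inverse of $q|_{[-1,0]}$. For an odd $n\ge3$, to be chosen below, and for $t\in\Omega$, put
\[
\widetilde H^t=H^t\circ Y\circ H^t\circ R_+^n .
\]
By \eqref{eq:H} and (W2),
\begin{equation}\label{eq:size}
H^t(R_+^n(z))\asymp e^{-\sigma(H^t)}\qquad\text{for }z\in V.
\end{equation}
Since $\sigma_k-m^k\to\infty$, the point $z'=Y(H^t(R_+^n(z)))$ lies in $(-\frac1{20},0)$. So $\widetilde H^t$ is well defined on $V$. It is increasing, because $Y$ and $R_+^n$ are both decreasing. If $H^t$ has time $p$, then
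\[
f_t^{p-1}\big(f_t(0)-\widetilde H^t(z)\big)=z'\qquad\text{and}\qquad f_t^{p+n}(z')=z.
\]
Thus $\widetilde H^t$ is a return branch of time $2p+n$.

\medskip\noindent\textbf{Step 1. The position of $z'$.}
Write $z'=-e^{-\Theta(\xi)}$. By \eqref{eq:q}, \eqref{eq:size} and (W1), there is an absolute constant $C_0$ such that $\xi$ belongs to the interval
\[
\Xi=\{\xi:|P(\xi)-\sigma_k|\le m^k+C_0\}.
\]
For every $\xi\in\Xi$ we have $P(\theta^{k-1})-P(\xi)=\theta^k+O(m^k)$. Since $\ell_+\le\phi(\theta^{k-1})=O(k)$ on $[0,\theta^{k-1}]$, it follows that
\[
\theta^{k-1}-\xi\ge c\,\theta^k/k>2\mu^{k-1}.
\]
By \eqref{eq:asym}, we also have $P(\xi)/P(\theta^{k-1})\ge1-\theta/N-o(1)$, and hence
\begin{equation}\label{eq:xi}
\xi\ge\big(1-\theta/N-o(1)\big)\,\theta^{k-1}.
\end{equation}
By \eqref{eq:N}, this exceeds $\theta^{k-2}+2\mu^{k-2}$. So $\ell_+=\phi$ and $\ell_-=\phi/\kappa$ on $\Xi$. Moreover, \eqref{eq:asym}, \eqref{eq:xi} and the inequality $\kappa(1-\theta/N)>\theta$ give $\Theta(\xi)\ge\theta^k+\mu^k$. That is,
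\begin{equation}\label{eq:zp}
0<|z'|\le\exp(-\theta^k-\mu^k).
\end{equation}

\medskip\noindent\textbf{Step 2. The choice of $n$.}
Put $\Gamma=\Theta+\log\ell_-$. At $y=q(z')$ we have $y\,|DY(y)|=|z'|/\ell(z')=e^{-\Gamma(\xi)}$. Take $z=0$. The chain rule, \eqref{eq:H} and \eqref{eq:size} give
\[
\sigma(\widetilde H^t)=\sigma(H^t)+\Gamma(\xi)+n\log2+O(1).
\]
On $\Xi$,
\[
0\le\frac{\Gamma'}{P'}=\frac{\kappa+\phi'/\phi}{\phi}\le\frac{2\kappa}N .
\]
So, with $\xi_k=P^{-1}(\sigma_k)\in\Xi$, we have for all $t\in\Omega$
\begin{equation}\label{eq:err}
\big|\sigma(\widetilde H^t)-\sigma_k-\Gamma(\xi_k)-n\log2\big|\le\Big(1+\frac{2\kappa}N\Big)m^k+O(1).
\end{equation}
Now $\Gamma(\xi_k)\le(\kappa+o(1))\theta^{k-1}$, whereas
\[
\sigma_{k+1}-\sigma_k=\int_{\theta^{k-1}}^{\theta^k}\ell_+\;-\;(\theta-1)\theta^k\ \ge\ (\theta-1)\big(N-\theta-o(1)\big)\theta^{k-1}.
\]
By \eqref{eq:N}, $\sigma_{k+1}-\sigma_k-\Gamma(\xi_k)\to\infty$. We can therefore choose an odd $n\ge3$, independent of $t$, such that $n\log2$ differs from this number by at most $1$. Since $1+2\kappa/N<m$, inequality \eqref{eq:err} gives
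\[
|\sigma(\widetilde H^t)-\sigma_{k+1}|\le m^{k+1}\qquad\text{for all }t\in\Omega .
\]

\medskip\noindent\textbf{Step 3. The new window.}
The number $\widetilde H^t(z)=H^t(z')$ has the sign of $z'+x(t)$. So $\widetilde H^t<0$ on $V$ at the endpoint of $\Omega$ where $x(t)=0$, and $\widetilde H^t>0$ on $V$ at the other endpoint. Move along $\Omega$ from the first endpoint to the second. Let $t''$ be the first parameter at which $\widetilde H^t(-\frac12)=0$. Let $t'$ be the last parameter before $t''$ at which $\widetilde H^t(0)=0$. On the interval $\widetilde\Omega$ bounded by $t'$ and $t''$,
\[
\widetilde H^t(-\tfrac12)\le0\le\widetilde H^t(0).
\]
Thus $\widetilde\Omega$, with the branches $\widetilde H^t$, is a $(k+1)$-window.

For $t\in\widetilde\Omega$, let $z$ be the zero of $\widetilde H^t$. Then $z'=-x(t)$, and \eqref{eq:zp} gives the required bound on $x(t)$.
\end{proof}

\begin{proof}[Proof of Lemma D]
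Let $k_0$ be large, and choose $n$ with $|\log Dg_n(0)+\sigma_{k_0}|\le m^{k_0}$. Since $f_t(0)=1-t$, the map $H^t=g_n-t$ is a return branch of $f_t$, of time $n+2$. With these branches, $\Omega_{k_0}=g_n([-\frac12,0])$ is a $k_0$-window. Its parameters are positive, and they tend to $0$ as $k_0\to\infty$.

Lemma~\ref{le:window} gives nested $k$-windows $\Omega_k$ for all $k\ge k_0$. Take $t\in\bigcap_k\Omega_k$, and let $H_k$ be the branch that $\Omega_k$ assigns to $t$. Property (1) is (W1), and property (2) holds because $t\in\Omega_{k+1}$.
\end{proof}

\end{document}
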